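\documentclass[letterpaper,12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\airy}{Ai}
\DeclareMathOperator{\Gam}{Gamma}
\DeclareMathOperator{\Bet}{Beta}

\title{Distribution Functions for Edge Eigenvalues in $\beta$--Ensembles:\\
Fredholm Determinant Representations for $0<\beta\le 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every $0<\beta\le2$ the Hermite, Laguerre and Jacobi $\beta$--ensembles are exact averages of determinantal ensembles, built from orthogonal polynomials whose recurrence is given by explicit independent random variables. In the edge scaling limit, every multiplicative statistic of the Airy$_\beta$ process becomes the expected Fredholm determinant of a random self--adjoint analogue of the Airy kernel. This kernel comes from a Schr\"odinger operator on the whole line with a piecewise linear potential and white noise of variance $4/\beta-2$. In particular, the determinant formula of Tracy and Widom for the $m^{th}$ largest GUE eigenvalue extends to all $0<\beta\le 2$.
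\end{abstract}

\section{Introduction}

\subsection{Motivation}

The $\beta$--ensemble of $N$ points with weight $w$ has joint density proportional to
\begin{equation}\label{density}
 \rho(x)=|\Delta(x)|^{\beta}\prod_{i=1}^N w(x_i),\qquad \Delta(x)=\prod_{i<j}(x_j-x_i).
\end{equation}
We consider the Hermite weight $e^{-x^2/2}$ on $\R$, the Laguerre weight $x^{p-1}e^{-x}$ on $(0,\infty)$, and the Jacobi weight $x^{p-1}(1-x)^{q-1}$ on $(0,1)$, where $p,q>0$. Throughout,
\[
 \theta=\beta/2,\qquad \varepsilon=1-\theta .
\]
The edge limit exists for all $\beta$.

\begin{thm}[Ram\'irez, Rider, Vir\'ag \cite{RRV}]\label{rrv}
Order the points of the Hermite ensemble as $x_1>x_2>\cdots$. As $N\to\infty$, the variables $N^{1/6}(2\sqrt N-x_m/\sqrt\theta)$ converge, in the sense of finite--dimensional distributions, to the eigenvalues $\Lambda_1<\Lambda_2<\cdots$ of the Dirichlet operator $-d^2/dx^2+x+(2/\sqrt\beta)B'(x)$ on $(0,\infty)$, where $B$ is a Brownian motion. Moreover $\Lambda_m\to\infty$ almost surely.
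\end{thm}

The points $-\Lambda_m$ form the Airy$_\beta$ process. Write $F_\beta(s,m)=\mathbb P(-\Lambda_m\le s)$ and $F_\beta(s,0)=0$. For $\beta=2$, Tracy and Widom \cite{TW1} worked with the formula
\begin{equation}\label{gue}
 F_2(s,m+1)-F_2(s,m)=\frac{(-1)^m}{m!}\frac{d^m}{d\lambda^m}\det(I-\lambda K_{\airy})_{L^2(s,\infty)}\Big|_{\lambda=1},
\end{equation}
and expressed the determinant through Painlev\'e II. The cases $\beta=1,4$ involve matrix kernels. They were treated in \cite{TW2} for $m=1$, and by Dieng \cite{Dieng} for all $m$.

These derivations start from a determinant or Pfaffian identity that is special to the three classical exponents. Painlev\'e representations have since been found for $\beta=6$ \cite{Rum,GIKM} and for even $\beta$ \cite{Even}. For general $\beta$, it is shown in \cite{Indep} that the law of each single ordered point is that of an order statistic of independent variables, with a possibly non--self--adjoint operator in the role of the kernel. In physical language, $\beta=2$ describes free fermions \cite{DLMS}, whereas the usual models for other $\beta$ have an inverse square interaction \cite{SLMS}.

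We show that for $\beta<2$ the interaction can be replaced, exactly, by independent disorder. This gives a determinantal description of the whole joint law.

The following heuristic suggested the result. The moments of a Gaussian multiplicative chaos produce a factor $|\Delta|^{-\gamma^2}$ (see \cite{FB}), which turns $\Delta^2$ into $|\Delta|^\beta$ when $\gamma^2=2-\beta$. Chhaibi and Najnudel \cite{CN} proved that chaos on the circle has independent Verblunsky coefficients. Biasing by a Toeplitz determinant preserves this independence. Their theorem is the closest antecedent of Theorem~\ref{finite}, although our proof makes no use of chaos. Related infinite Jacobi matrices were studied in \cite{BFS}.

\subsection{Statement of the Main Results}

Let $\mu$ be a probability measure on $\R$ with finite moments and at least $N$ points in its support. Its \emph{orthogonal polynomial ensemble} is the probability measure
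\begin{equation}\label{ope}
 \frac{1}{N!\,h_N(\mu)}\,\Delta(x)^2\,d\mu(x_1)\cdots d\mu(x_N),\qquad
 h_N(\mu)=\det\Big(\int x^{j+k}\,d\mu\Big)_{0\le j,k<N}.
\end{equation}
This is a determinantal process whose kernel is the Christoffel--Darboux kernel of $\mu$. We denote its expectation by $\langle\,\cdot\,\rangle_\mu$.

Let $J$ be a symmetric tridiagonal matrix with diagonal $a_1,a_2,\dots$ and positive off--diagonal $b_1,b_2,\dots$. In the Laguerre and Jacobi cases we use coordinates $z_j$ defined by
\[
 a_k=z_{2k-2}+z_{2k-1},\qquad b_k^2=z_{2k-1}z_{2k},\qquad z_0=0 .
\]
In the Jacobi case we further write $z_j=(1-y_{j-1})y_j$ with $y_0=0$. Given a sequence $(r_k)$ and numbers $P,Q$, take the coordinates to be independent, with laws
\begin{equation}\label{table}
\begin{array}{lll}
\text{Hermite:}& a_k\sim N(0,\varepsilon), & b_k^2\sim\varepsilon\Gam(r_k),\\[3pt]
\text{Laguerre:}& z_{2k-1}\sim\varepsilon\Gam(P+r_k), & z_{2k}\sim\varepsilon\Gam(r_k),\\[3pt]
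\text{Jacobi:}& y_{2k-1}\sim\Bet(P+r_k,\,Q+r_k),\quad & y_{2k}\sim\Bet(r_k,\,P+Q+r_{k+1}).
\end{array}
\end{equation}
Here $N(0,\varepsilon)$ has variance $\varepsilon$, and $\Gam(r)$ has shape $r$ and scale $1$.

For $0<\beta<2$, let $J_N$ be the \emph{infinite} matrix \eqref{table} with
\begin{equation}\label{params}
 r_k=\frac k\varepsilon-\min(k,N),\qquad P=\frac{p-\theta}{\varepsilon},\qquad Q=\frac{q-\theta}{\varepsilon}.
\end{equation}
Since $r_k\ge k\theta/\varepsilon$, all the shape parameters are positive. For $\beta=2$ we take the limit $\varepsilon\to0$, which is the nonrandom recurrence matrix of the classical polynomials. Almost surely $b_k=O(k)$. By Carleman's criterion, $J_N$ is therefore essentially self--adjoint on $\ell^2(\mathbb N)$. Let $\mu_N$ be its spectral measure at the first basis vector.

\begin{thm}\label{finite}
Let $0<\beta\le2$ and $N\ge1$, and let $w$ be the Hermite, Laguerre or Jacobi weight. Sample $J_N$, and then sample $N$ points from the orthogonal polynomial ensemble of $\mu_N$. The resulting points have the law \eqref{density}. Consequently, for bounded Borel $f$,
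\begin{equation}\label{finitedet}
 \E\prod_{i=1}^N\big(1-f(x_i)\big)=\E\det\big(\delta_{jk}-f(J_N)_{jk}\big)_{1\le j,k\le N}.
\end{equation}
\end{thm}

Equivalently, put one free fermion on each of the first $N$ sites of the random chain $J_N$ and measure their energies. The outcome is the $\beta$--ensemble.

For the edge limit, let $B$ be a two--sided standard Brownian motion. Define on $L^2(\R)$
\begin{equation}\label{H}
 H=-\frac{d^2}{dx^2}+V(x)+\sigma B'(x),\qquad \sigma^2=\frac4\beta-2,\qquad
 V(x)=\begin{cases}x,&x\ge0,\\ 2x/\beta,&x<0.\end{cases}
\end{equation}
This operator is almost surely self--adjoint (Section~\ref{sec:op}). Let $\chi$ denote multiplication by the indicator function of $(0,\infty)$.

\begin{thm}\label{edge}
Let $0<\beta\le2$, and let $f:\R\to[0,1]$ be a Borel function whose support is bounded above. Then $\chi f(H)\chi$ is almost surely trace class, and
\begin{equation}\label{edgedet}
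 \E\prod_{m\ge1}\big(1-f(\Lambda_m)\big)=\E\det\big(I-\chi f(H)\chi\big).
\end{equation}
\end{thm}

\begin{cor}\label{mth}
Put $K_s=\chi\,1_{(-\infty,-s)}(H)\,\chi$. For $0<\beta\le2$ and $m\ge0$,
\begin{equation}\label{recursion}
 F_\beta(s,m+1)-F_\beta(s,m)=\E\left[\frac{(-1)^m}{m!}\frac{d^m}{d\lambda^m}\det(I-\lambda K_s)\Big|_{\lambda=1}\right].
\end{equation}
In particular, the Tracy--Widom distribution is $F_\beta(s,1)=\E\det(I-K_s)$.
\end{cor}

At $\beta=2$ both the noise and the corner of $V$ disappear. The kernel of $K_s$ is then
\[
 \int_s^\infty\airy(x+t)\airy(y+t)\,dt=K_{\airy}(x+s,y+s),
\]
so \eqref{recursion} reduces to \eqref{gue}. Both theorems are classical in this case, and we assume $\beta<2$ in the proofs.

Theorem~\ref{finite} is proved in Section~\ref{sec:finite}, and Theorem~\ref{edge} in Section~\ref{sec:edge}. Section~\ref{sec:app} identifies the limiting random determinantal process and specializes to real matrices. It also explains why the results stop at $\beta=2$.

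\section{Preliminaries}

\subsection{Determinants and Jacobi matrices}

We write $\mu(\varphi)=\int\varphi\,d\mu$. Let $\pi_0,\pi_1,\dots$ be the orthonormal polynomials of the spectral measure $\mu$ of $J$, so that $\varphi(J)_{jk}=\mu(\varphi\,\pi_{j-1}\pi_{k-1})$. We use the classical identities
\begin{equation}\label{hankel}
 h_N(\mu)=\prod_{k=1}^{N-1}b_k^{2(N-k)},\qquad
 \Big\langle\prod_i\varphi(x_i)\Big\rangle_\mu=\det\big(\varphi(J)_{jk}\big)_{j,k\le N}.
\end{equation}

\begin{lemma}\label{poly}
Let $F$ be a symmetric polynomial in $N$ variables and $\varphi$ a polynomial in one variable, both of degree at most $d$. Then $\langle F\rangle_\mu$ and $\mu(\varphi)$ are polynomials in the $a_k$ and $b_k^2$ with $k\le N+d$. These polynomials are the same for all $J$ of size greater than $N+d$, finite or infinite.
\end{lemma}

\begin{proof}
The measure \eqref{ope} equals $\det(\pi_{k-1}(x_j))^2\prod d\mu(x_j)/N!$. Since $F$ is symmetric, one of the two determinants may be replaced by $N!\prod_j\pi_{j-1}(x_j)$. A monomial $\prod x_j^{n_j}$ of $F$ then contributes $\det\big((J^{n_j})_{jk}\big)_{j,k\le N}$.

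This determinant is unchanged when $J$ is conjugated by a diagonal matrix, and so is $\mu(x^n)=(J^n)_{11}$. Choose the conjugation so that the two off--diagonals become $(1,1,\dots)$ and $(b_1^2,b_2^2,\dots)$, and expand the powers as sums over paths.
\end{proof}

We need the tridiagonal models of Dumitriu and Edelman \cite{DE} (Hermite and Laguerre) and of Killip and Nenciu \cite{KN} (Jacobi), including their description of the spectral weights.

\begin{thm}[\cite{DE,KN}]\label{tridiag}
Let $\nu,P,Q>0$, and let $W(t)$ be $e^{-t^2/2\varepsilon}$, $t^{P-1}e^{-t/\varepsilon}$ or $t^{P-1}(1-t)^{Q-1}$ in the three respective cases. Let $t_1,\dots,t_M$ have density proportional to $|\Delta(t)|^{2\nu}\prod W(t_i)$. Let $(\omega_1,\dots,\omega_M)$ be an independent Dirichlet vector with all parameters equal to $\nu$. Then the $M\times M$ Jacobi matrix of $\sum\omega_i\delta_{t_i}$ has the law \eqref{table} with $r_k=\nu(M-k)$.
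\end{thm}

\subsection{Recursion formula for the moments}

Let $\kappa(x)$ be $1$, $x$ or $x(1-x)$ in the three respective cases. Call a polynomial $v$ \emph{admissible} if it is divisible by $\kappa$. Then $vw'/w$ and $vW'/W$ are polynomials. For measures $\alpha,\alpha'$ with finite moments put
\[
 [\alpha,\alpha']=\iint\frac{v(s)-v(t)}{s-t}\,d\alpha(s)\,d\alpha'(t).
\]
The integrand is a polynomial, equal to $v'$ on the diagonal. Let $X=\sum_{i\le N}\delta_{x_i}$. For a symmetric polynomial $F$, define $D_vF=\sum_i v(x_i)\partial_iF$ and
\begin{equation}\label{loop}
 \mathcal E_vF=\frac1\rho\sum_i\partial_i\big(v(x_i)F\rho\big)
 =D_vF+F\cdot\big(\theta[X,X]+\varepsilon X(v')+X(vw'/w)\big).
\end{equation}
This is again a symmetric polynomial.

\begin{lemma}\label{unique}
Suppose that a permutation invariant probability measure on $\R^N$ has finite moments, and that every $\mathcal E_vF$ with $v$ admissible has mean zero under it. Then it is the ensemble \eqref{density}.
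\end{lemma}

\begin{proof}
The ensemble \eqref{density} has this property, by integration by parts. It has exponential moments, so it is determined by its moments. It remains to show that the property determines the mean of every symmetric polynomial $G$.

Write $G$ as a polynomial in the power sums. The chain rule shows that
\[
 \mathcal LG=\rho^{-1}\sum_i\partial_i\big(\kappa(x_i)\,\rho\,\partial_iG\big)
\]
is a finite sum of terms $\mathcal E_vF$ with $v=\kappa x^n$. Hence $\mathcal LG$ has mean zero.

The operator $\mathcal L$ does not raise the degree. In the Hermite and Laguerre cases its degree preserving part is $-\sum x_i\partial_i$. In the Jacobi case it is
\[
 -\sum_i x_i^2\partial_i^2-(p+q)\sum_i x_i\partial_i-\beta\sum_{i\ne j}\frac{x_i^2}{x_i-x_j}\,\partial_i .
\]
This operator is triangular on the monomial symmetric polynomials with respect to dominance order \cite{Stan}. Its diagonal entry at the partition $\eta$ is $-\sum_i\eta_i(\eta_i-1+p+q+\beta(N-i))$, which is nonzero unless $\eta$ is empty. By induction on the degree, every symmetric polynomial is a constant plus an element of the range of $\mathcal L$. That constant is its mean.
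\end{proof}

\section{The finite $N$ ensembles}\label{sec:finite}

We first prove an identity for a family of finite matrices. We then continue it in the parameters to a point at which the matrix no longer terminates.

\subsection{An auxiliary gas}

In the setting of Theorem~\ref{tridiag}, take $M>N$. Consider triples $(t,\omega,S)$, where $S\subset\{1,\dots,M\}$ has $N$ elements, with law proportional to
\begin{equation}\label{aux}
 |\Delta(t)|^{2\nu}\prod_{i=1}^M W(t_i)\,\omega_i^{\nu-1}\ \cdot\ \Delta(t_S)^2\prod_{i\in S}\omega_i .
\end{equation}
Denote its expectation by $\E'$. Put $x=t_S$ and
\[
 \mu=\sum_i\omega_i\delta_{t_i},\qquad T=\sum_i\delta_{t_i},\qquad X=\sum_{i\in S}\delta_{t_i},\qquad U=\nu T+X,\qquad c=\nu M+N .
\]
Thus $c$ is the total mass of $U$. The combination $U$ is suggested by the factorization of double Jack and Macdonald polynomials in \cite{BLM}.

We record three consequences of \eqref{aux}.
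\begin{enumerate}
\item[(a)] Given $(t,\omega)$, the unordered points $x$ form the orthogonal polynomial ensemble of $\mu$.

\item[(b)] Summing the last factor of \eqref{aux} over $S$ gives $h_N(\mu)$. So $\mu$ has the law of Theorem~\ref{tridiag}, biased by $\prod_{k<N} b_k^{2(N-k)}$. In all three cases this bias adds $\max(N-k,0)$ to $r_k$. In the Jacobi case this follows from $b_k^2=(1-y_{2k-2})y_{2k-1}(1-y_{2k-1})y_{2k}$. Hence the Jacobi matrix of $\mu$ has the law \eqref{table} with
\begin{equation}\label{rk}
 r_k=c-\nu k-\min(k,N).
\end{equation}

\item[(c)] Given $(t,S)$, the vector $\omega$ is Dirichlet with parameters $\nu+1_{i\in S}$, which are the masses of $U$. The first two Dirichlet moments give
\begin{equation}\label{dirichlet}
 U(\varphi)=c\,\E'\big[\mu(\varphi)\mid t,S\big],\qquad
 [U,U]+U(v')=c(c+1)\,\E'\big[\,[\mu,\mu]\mid t,S\big].
\end{equation}
\end{enumerate}

\begin{prop}\label{key}
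Let $v$ be admissible, let $g=vW'/W$, and let $F=F(x)$ be a symmetric polynomial. Then
\begin{multline}\label{keyeq}
 \E'\Big[D_vF+F\cdot\Big(\big(1+\tfrac1\nu\big)[X,X]-\tfrac1\nu X(v'+g)\Big)\Big]\\
 =-\frac c\nu\,\E'\Big[F\cdot\Big(\mu(g-\nu v')+(c+1)[\mu,\mu]-2[\mu,X]\Big)\Big].
\end{multline}
\end{prop}

\begin{proof}
Given $S$, the density of $t$ is proportional to $|\Delta(t)|^{2\nu}\Delta(t_S)^2\prod W(t_i)$. Integrate by parts along the vector field $\sum_{i\le M}v(t_i)\partial_{t_i}$. There are no boundary terms, because $vW$ vanishes at the endpoints. We obtain
\[
 \E'\Big[D_vF+F\cdot\Big((1-\nu)T(v')+\nu[T,T]+[X,X]-X(v')+T(g)\Big)\Big]=0 .
\]
Substitute $T=(U-X)/\nu$. The terms without $U$ form the left side of \eqref{keyeq}. The remaining terms are
\[
 \frac1\nu\,\E'\Big[F\cdot\Big(U(g-\nu v')+\big([U,U]+U(v')\big)-2[U,X]\Big)\Big].
\]
Since $F$ and $X$ are functions of $(t,S)$, we may apply \eqref{dirichlet} to each term. This gives \eqref{keyeq}.
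\end{proof}

\subsection{Specialization of the parameters}

\begin{proof}[Proof of Theorem~\ref{finite}]
Fix $N$, $\varepsilon$, $v$ and $F$, and condition on $\mu$ in \eqref{keyeq}. By (a) and Lemma~\ref{poly}, each side becomes the expectation of a polynomial in a fixed finite set of the coordinates \eqref{table}, as soon as $M$ is large enough. The coefficients are polynomials in $c,\nu,1/\nu,P,Q$.

The coordinates are independent. The $n^{th}$ moments of $\Gam(r)$ and $\Bet(r,r')$ are $(r)_n$ and $(r)_n/(r+r')_n$, where $(r)_n=r(r+1)\cdots(r+n-1)$. By \eqref{rk}, both sides of \eqref{keyeq} are therefore rational functions of $(c,\nu,P,Q)$ with no further dependence on $M$. For all $\nu,P,Q>0$ they agree at the infinitely many values $c=\nu M+N$. So they agree identically.

Now evaluate them at
\[
 c=0,\qquad \nu=-\frac1\varepsilon,\qquad P=1+\frac{p-1}{\varepsilon},\qquad Q=1+\frac{q-1}{\varepsilon}.
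\]
At this point \eqref{rk}, $P$ and $Q$ take the values \eqref{params}. All shape parameters are positive, so no denominator vanishes, and the rational functions are the corresponding expectations for $J_N$.

The right side of \eqref{keyeq} is zero because of the factor $c$. On the left we have $1+1/\nu=\theta$, $-1/\nu=\varepsilon$ and $\varepsilon g=vw'/w$. Comparison with \eqref{loop} gives
\[
 \E\,\langle\mathcal E_vF\rangle_{\mu_N}=0 .
\]
The averaged ensemble is permutation invariant, and it has finite moments by Lemma~\ref{poly}. Lemma~\ref{unique} identifies it with \eqref{density}. Formula \eqref{finitedet} follows from \eqref{hankel}.
\end{proof}

As an illustration, take the Hermite case. One has $\langle(\sum x_i)^2\rangle_{\mu_N}=(a_1+\dots+a_N)^2+b_N^2$, whose mean is $\varepsilon N+\theta N=N$, as it must be. A fraction $\varepsilon$ of the variance comes from the disorder, and a fraction $\theta$ from the determinantal sampling.

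\section{Edge scaling}\label{sec:edge}

In this section $w$ is the Hermite weight.

\subsection{The limiting operator}\label{sec:op}

Put $Y(x)=\int_0^xV+\sigma B(x)$ and $u^{[1]}=u'-Yu$. The expression \eqref{H} means
\[
 Hu=-(u^{[1]})'-Yu^{[1]}-Y^2u .
\]
Its domain consists of the $u\in L^2(\R)$ such that $u$ and $u^{[1]}$ are locally absolutely continuous and $Hu\in L^2(\R)$. Weyl's theory applies to such operators \cite{EGNT}.

We use two results of Minami on the operator $-d^2/dx^2+\alpha x+\sigma B'(x)$ on $(0,\infty)$. For $\alpha>0$ it is almost surely limit point at infinity, with discrete spectrum \cite[Theorem 2]{Min2}. For $\alpha<0$ it is again almost surely limit point at infinity \cite{Min1}, \cite[Theorem 3]{Min2}. Apply these to the two half--lines. It follows that $H$ is limit point at both ends, and hence self--adjoint.

The equation $Hu=\ii u$ is the system
\begin{equation}\label{ode}
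 u'=Yu+u^{[1]},\qquad (u^{[1]})'=-(\ii+Y^2)u-Yu^{[1]} .
\end{equation}
It has solutions $u_\pm$ that are square integrable near $\pm\infty$, unique up to scalars. The resolvent $G=(H-\ii)^{-1}$ has the symmetric kernel
\begin{equation}\label{green}
 G(x,y)=\frac{u_-(x)\,u_+(y)}{u_-^{[1]}u_+-u_-u_+^{[1]}},\qquad x\le y .
\end{equation}
The denominator is a nonzero constant. Green's formula gives
\begin{equation}\label{ward}
 \int_\R|G(x,y)|^2\,dy=\im G(x,x).
\end{equation}

\subsection{Convergence on bounded intervals}

Let $L=N^{1/3}$ and $b=\sqrt{\theta N}$, and define
\[
 H_N=L^2\,(2-J_N/b).
\]
The map $x\mapsto L^2(2-x/b)$ is the scaling of Theorem~\ref{rrv}.

Relabel the sites by $j=N-k\le N-1$, and identify site $j$ with the function $L^{1/2}1_{[j/L,(j+1)/L)}$. This embeds $\ell^2(\mathbb N)$ isometrically in $L^2(\R)$. The first $N$ sites are exactly those that lie in $[0,\infty)$. For bounded $\varphi$, we extend $\varphi(H_N)$ by zero on the orthogonal complement of the embedded space. The right side of \eqref{finitedet}, for the rescaled points, is then $\E\det(I-\chi f(H_N)\chi)$.

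Put $\gamma_j=b_{N-j}/b$, with $b_0=0$, and put $\xi_j=L\gamma_j(u_j-u_{j-1})$. Then
\begin{equation}\label{discrete}
 (H_Nu)_j=-L(\xi_{j+1}-\xi_j)+L(Y_{j+1}-Y_j)u_j,
\end{equation}
where $Y_0=0$ and $Y_{j+1}-Y_j=L(2-\gamma_j-\gamma_{j+1}-a_{N-j}/b)$.

\begin{lemma}\label{donsker}
The matrices $J_N$ and the path $B$ can be defined on one probability space so that, almost surely, $Y_{\lfloor Lx\rfloor}\to Y(x)$ and $\gamma_{\lfloor Lx\rfloor}\to1$ locally uniformly on $\R$.
\end{lemma}

\begin{proof}
Write $\gamma_j^2=1+\delta_j$ and fix $R>0$. By \eqref{table} and \eqref{params}, uniformly for $|j|\le RL+1$,
\[
 \E\delta_j=-\frac{V(j/L)}{L^2},\qquad \operatorname{Var}\delta_j=\frac{\varepsilon+o(1)}{\theta N},\qquad \E\delta_j^4=O(N^{-2}).
\]
Hence $L\max|\delta_j|$ and $L\sum\delta_j^2$, taken over this range, tend to zero in probability. Also $|\gamma_j-1-\delta_j/2|\le\delta_j^2/2$.

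Up to a uniformly negligible error, $(Y_j)$ is therefore the two--sided random walk with the independent increments $-L(\delta_j+a_{N-j}/b)$. These have mean $V(j/L)/L$, variance $(2\varepsilon/\theta+o(1))/L$, and fourth moment $O(L^{-2})$. Since $2\varepsilon/\theta=\sigma^2$, the invariance principle gives convergence in law. Skorokhod's representation theorem gives the coupling.
\end{proof}

We use this coupling from now on. Write $\|\cdot\|_2$ for the Hilbert--Schmidt norm, and $\chi_A$ for multiplication by $1_A$.

\begin{lemma}\label{local}
Almost surely, $\|\chi_A\varphi(H_N)-\chi_A\varphi(H)\|_2\to0$ for every bounded interval $A$ and every continuous $\varphi$ of compact support.
\end{lemma}

\begin{proof}
Put $u^{[1]}_j=\xi_j-Y_ju_j$. By \eqref{discrete}, the equation $(H_Nu)_j=\ii u_j$ says that $\xi_{j+1}=u_j^{[1]}+(Y_{j+1}-\ii/L)u_j$. For $j\le N-2$ it follows that
\[
 u_{j+1}-u_j=\frac{\xi_{j+1}}{L\gamma_{j+1}},\qquad
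 u^{[1]}_{j+1}-u^{[1]}_j=-\frac{\ii u_j}{L}-\frac{Y_{j+1}\xi_{j+1}}{L\gamma_{j+1}} .
\]
This is a linear difference system with step $1/L$. Its coefficients converge locally uniformly to those of \eqref{ode}. By Gronwall's inequality, its solutions converge locally uniformly whenever their data at $j=0$ converge.

Let $u_{+,N}$ be a nonzero solution that also satisfies the equation at the last site $j=N-1$, where $\xi_N=0$. Let $u_{-,N}$ be a nonzero solution that is square summable at $-\infty$. Normalize both by $|u_0|^2+|u_0^{[1]}|^2=1$. Summation by parts in \eqref{discrete} gives, respectively,
\[
 \frac1L\sum_{0\le j<N}|u_j|^2=\im\big(u_0^{[1]}\overline{u_0}\big)\le\tfrac12,\qquad
 \frac1L\sum_{j<0}|u_j|^2=-\im\big(u_0^{[1]}\overline{u_0}\big)\le\tfrac12 .
\]
There is no term at $-\infty$, because $J_N$ is essentially self--adjoint. By Fatou's lemma, every subsequential limit of $u_{\pm,N}$ is square integrable near $\pm\infty$. It is therefore a nonzero multiple of $u_\pm$.

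By \eqref{discrete}, the kernel of the embedded resolvent $G_N=(H_N-\ii)^{-1}$ is given by \eqref{green} with the step functions $u_{\pm,N}$ in place of $u_\pm$. That formula does not depend on the normalization of the solutions. Hence $G_N(x,y)\to G(x,y)$ locally uniformly.

The resolvent identity gives \eqref{ward} for $G_N$ as well, so $\|\chi_AG_N\|_2\to\|\chi_AG\|_2$. Together with the convergence of the kernels, this yields
\begin{equation}\label{hs}
 \|\chi_A(G_N-G)\|_2\to0 .
\end{equation}
The kernels are symmetric, the operators have norm at most $1$, and $A$ is arbitrary. So \eqref{hs} implies that $G_N\to G$ and $G_N^*\to G^*$ strongly. By the Stone--Weierstrass theorem, $\psi(H_N)\to\psi(H)$ strongly for every continuous $\psi$ that vanishes at infinity, and the same holds for the adjoints.

Finally, $\chi_A\varphi(H_N)=\chi_AG_N\,\psi(H_N)$ with $\psi(E)=(E-\ii)\varphi(E)$. The lemma now follows from \eqref{hs}.
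\end{proof}

\subsection{The tail of the trace}

To pass from bounded intervals to $(0,\infty)$, we apply Theorem~\ref{finite} with fewer particles.

We need one moment bound for the Hermite ensemble with $n$ points. Put $\tilde x_i=x_i/(2\sqrt{\theta n})$, fix $\tau>0$, and let $d=\lfloor\tau n^{2/3}\rfloor$. Gorin and Shkolnikov \cite[Section 2]{GS} proved that $\frac12\sum_i(\tilde x_i^{\,d}+\tilde x_i^{\,d-1})$ converges, together with its moments, as $n\to\infty$. In particular its mean is bounded. The odd power has mean zero, so the mean of the even power is bounded. An even power of a real number is at most the sum of any smaller even power and any larger one. Taking $\tau=1$ and $\tau=3$, we get a constant $C=C(\beta)$ such that
\begin{equation}\label{gs}
 \limsup_{n\to\infty}\E\sum_{i=1}^n\tilde x_i^{\,2\ell}\le C\qquad\text{whenever }\ell/n^{2/3}\to1 .
\end{equation}

\begin{lemma}\label{tail}
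Let $f:\R\to[0,1]$ be Borel and vanish on $(E,\infty)$. For every $R\ge0$,
\[
 \limsup_{N\to\infty}\E\,\big\|\chi_{(R,\infty)}\sqrt f(H_N)\big\|_2^2\le Ce^{E-R}.
\]
\end{lemma}

\begin{proof}
Let $\ell=\lfloor L^2\rfloor$ and $n=N-\lfloor RL\rfloor$. Only the sites $k\le n$ meet $(R,\infty)$. Since $J_N/(2b)=1-H_N/(2L^2)$, for large $N$ we have
\[
 \big\|\chi_{(R,\infty)}\sqrt f(H_N)\big\|_2^2\le\sum_{k\le n}f(H_N)_{kk}
 \le\Big(1-\frac{E}{2L^2}\Big)^{-2\ell}(2b)^{-2\ell}\sum_{k\le n}(J_N^{2\ell})_{kk}.
\]
Expand $\E(J_N^{2\ell})_{kk}$ as a sum over closed paths. Each term is a product of Gaussian moments, which are nonnegative, and of factors $\E b_j^{2e}=\varepsilon^e(r_j)_e$, which increase with $r_j$. By \eqref{params}, replacing $N$ by $n\le N$ can only increase each $r_j$. Therefore
\[
 \sum_{k\le n}\E(J_N^{2\ell})_{kk}\le\sum_{k\le n}\E(J_n^{2\ell})_{kk}=\E\sum_{i=1}^nx_i^{2\ell}.
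\]
The equality is Theorem~\ref{finite} for $n$ points. The expectation in the lemma is thus at most
\[
 \Big(1-\frac{E}{2L^2}\Big)^{-2\ell}\Big(\frac nN\Big)^{\ell}\,\E\sum_{i=1}^n\tilde x_i^{\,2\ell}.
\]
The first two factors tend to $e^E$ and $e^{-R}$, and \eqref{gs} bounds the third.
\end{proof}

\subsection{The distribution function as an averaged Fredholm determinant}

\begin{proof}[Proof of Theorem~\ref{edge}]
First let $f$ be continuous, with compact support in $(-\infty,E)$. Apply Lemma~\ref{local} on $(R,R')$, then Lemma~\ref{tail} and Fatou's lemma, and let $R'\to\infty$. This gives
\begin{equation}\label{limtail}
 \E\,\big\|\chi_{(R,\infty)}\sqrt f(H)\big\|_2^2\le Ce^{E-R}.
\end{equation}
The two lemmas and \eqref{limtail} show that $\chi\sqrt f(H_N)\to\chi\sqrt f(H)$ in Hilbert--Schmidt norm, in probability. Hence $\chi f(H_N)\chi\to\chi f(H)\chi$ in trace norm, in probability. The determinants lie in $[0,1]$, so
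\[
 \E\det(I-\chi f(H_N)\chi)\to\E\det(I-\chi f(H)\chi).
\]
By Theorem~\ref{finite}, the left side equals $\E\prod_i\big(1-f(L^2(2-x_i/b))\big)$. By Theorem~\ref{rrv}, this tends to $\E\prod_m(1-f(\Lambda_m))$. So \eqref{edgedet} holds for such $f$.

Next, consider the random measure $A\mapsto\tr\chi1_A(H)\chi$. By \eqref{limtail} with $R=0$ and monotone convergence, its expected mass on $(-\infty,E)$ is at most $Ce^E$. This proves the trace class assertion.

Suppose that Borel functions $f_n:\R\to[0,1]$ vanish on $[E,\infty)$ and converge pointwise to $f$. The trace norm of $\chi(f_n-f)(H)\chi$ is at most the integral of $|f_n-f|$ against the random measure above, so it tends to zero. Hence the right side of \eqref{edgedet} passes to the limit. The left side does too, since only finitely many $\Lambda_m$ lie below $E$.

The functions $(-\infty,E)\to[0,1]$ that satisfy \eqref{edgedet} therefore form a class that is closed under pointwise limits and contains the continuous functions of compact support. Such a class contains all Borel functions.
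\end{proof}

\begin{proof}[Proof of Corollary~\ref{mth}]
Let $n(s)$ be the number of points $-\Lambda_m$ above $s$. Then $F_\beta(s,m+1)-F_\beta(s,m)=\mathbb P(n(s)=m)$. Taking $f=\lambda1_{(-\infty,-s)}$ with $0\le\lambda\le1$ gives
\begin{equation}\label{gen}
 \E(1-\lambda)^{n(s)}=\E\det(I-\lambda K_s).
\end{equation}
The eigenvalues of $K_s$ lie in $[0,1]$. So $\det(I-\lambda K_s)$ is a power series in $1-\lambda$ with nonnegative coefficients. Take the expectation term by term and compare coefficients.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{A random Airy kernel}

The restriction of $H$ to $(0,\infty)$ has discrete spectrum. By \cite[Sections 8 and 9]{EGNT}, the equation $H\psi=E\psi$ then has a nontrivial solution $\psi_E$ that is real entire in $E$ and square integrable near $+\infty$. Moreover, there is a measure $\mu_H$ for which the map $u\mapsto\int u\,\psi_E\,dx$ is unitary from $L^2(\R)$ onto $L^2(\mu_H)$ and carries $H$ to multiplication by $E$. Green's formula gives
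\begin{equation}\label{kernel}
 \mathcal K(E,E'):=\int_0^\infty\psi_E\,\psi_{E'}\,dx
 =\frac{\psi_E^{[1]}(0)\,\psi_{E'}(0)-\psi_E(0)\,\psi_{E'}^{[1]}(0)}{E-E'} .
\end{equation}
For $\beta=2$ one can take $\psi_E(x)=\airy(x-E)$, and $\mu_H$ is Lebesgue measure.

\begin{cor}
Let $0<\beta\le2$. Given $B$, sample the determinantal process with kernel \eqref{kernel} and reference measure $\mu_H$. The unconditional law of its points is that of $\{\Lambda_m\}$.
\end{cor}

\begin{proof}
The unitary map carries $\chi$ to the projection with kernel $\mathcal K$. This projection is locally trace class by Theorem~\ref{edge}, so the determinantal process exists \cite{Sosh}. Its conditional expectation of $\prod(1-f)$ is
\[
 \det\big(I-\sqrt f\,\mathcal K\sqrt f\,\big)_{L^2(\mu_H)}=\det(I-\chi f(H)\chi).
\]
Average over $B$ and apply \eqref{edgedet}. These functionals determine the law of a point process.
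\end{proof}

In particular, the $k$--point correlation measure of $\{\Lambda_m\}$ is
\[
 \E\Big[\det\big(\mathcal K(E_i,E_j)\big)_{i,j\le k}\ d\mu_H(E_1)\cdots d\mu_H(E_k)\Big].
\]

\subsection{The GOE and the real Wishart ensembles}

For $\beta=1$, the shape parameters \eqref{params} are the integers $r_k=\max(k,2k-N)$.

Let $Z$ be an $n\times N$ matrix of independent real standard Gaussians, with $n\ge N$. The eigenvalues of $Z^tZ/2$ form the Laguerre ensemble with $p=(n-N+1)/2$. After rescaling, Theorem~\ref{finite} says that the eigenvalues of $Z^tZ$ form the averaged orthogonal polynomial ensemble of the Jacobi matrix with independent coordinates
\[
 z_{2k-1}\sim\Gam(n-N+r_k),\qquad z_{2k}\sim\Gam(r_k).
\]

At the edge, our results can also be read as the exact solution of a disordered system. The operator $1_{(-\infty,-s)}(H)$ is the Fermi projection at chemical potential $-s$, and $K_s$ governs the fermions in $(0,\infty)$. By \eqref{gen}, after averaging over the disorder, their number has the same law as $n(s)$.

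For $\beta=1$ the noise has variance $2$, and the slopes of $V$ are $1$ and $2$. Dieng's formula \cite{Dieng} for the left side of \eqref{gen} then gives, for $0\le\lambda\le1$,
\[
 \big(\E\det(I-\lambda K_s)\big)^2=\exp\Big(-\int_s^\infty(x-s)\,\mathsf q(x)^2\,dx\Big)\,
 \frac{1-\lambda+\cosh\zeta-\sqrt{\tilde\lambda}\,\sinh\zeta}{2-\lambda}.
\]
Here $\tilde\lambda=2\lambda-\lambda^2$ and $\zeta=\int_s^\infty\mathsf q$. The function $\mathsf q$ solves $\mathsf q''=x\mathsf q+2\mathsf q^3$ with $\mathsf q\sim\sqrt{\tilde\lambda}\,\airy$ at $+\infty$.

\subsection{The range $\beta>2$}

For integers $r\ge1$, Forrester's decimation theorem \cite{For} gives
\[
 F_{2r}(s,m)=F_{2/r}(r^{2/3}s,\,rm)
\]
in our normalization. The case $r=2$ is the interlacing of the GSE and the GOE. Corollary~\ref{mth} therefore also expresses $F_\beta(s,m)$ for every even $\beta$.

Our theorems do not cover the other values $\beta>2$, where $\varepsilon$ and $\sigma^2$ are negative. There is a real obstruction. Any ensemble of $N$ distinct points is trivially an average of orthogonal polynomial ensembles, if one takes $\mu$ to be supported on the points themselves. Beyond $\beta=2$, only atomic measures can occur.

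\begin{prop}
Let $\beta>2$ and $N\ge2$. If \eqref{density} is the averaged orthogonal polynomial ensemble of a random measure $\mu$, then $\mu$ is almost surely purely atomic.
\end{prop}

\begin{proof}
The one--point measure $\sum_{k<N}\pi_k^2\,d\mu$ dominates $\mu$. So $\mu$ is almost surely carried by the open interval on which $w$ is defined. Let $A$ be a compact subinterval. Since $\beta>2$, the function $|x_1-x_2|^{-3}$ is integrable over $A^N$ against \eqref{density}. Almost surely, for every such $A$, it is therefore integrable over $A^N$ against \eqref{ope}.

Suppose that $\mu$ has a nonzero continuous part $\mu_c$. Choose disjoint compact subintervals $A_1,A_3,\dots,A_N$ of positive $\mu_c$--measure. On $A_1\times A_1\times A_3\times\dots\times A_N$, the function $\Delta(x)^2$ is at least a constant times $(x_1-x_2)^2$. The diagonal is null for $\mu_c\otimes\mu_c$, so
\[
 \iint_{A_1\times A_1}|x-y|^{-1}\,d\mu_c(x)\,d\mu_c(y)<\infty .
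\]
Hence the set $\{(x,y)\in A_1^2:|x-y|\le|A_1|/n\}$ has measure $o(1/n)$. But if we cut $A_1$ into $n$ equal pieces, the Cauchy--Schwarz inequality shows that this measure is at least $\mu_c(A_1)^2/n$. This is a contradiction.
\end{proof}

\end{document}
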